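\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\title{Positive Currents of Every Roughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dVol}{\operatorname{dVol}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

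\begin{document}

\begin{abstract}
Filip and Tosatti showed that a nef $(1,1)$ class on a $K3$ surface need not be semipositive. We show that semipositivity can fail at every point of the H\"older scale between $C^0$ and $C^2$. In particular, there is a nef class whose only closed positive current has $C^{1,\beta}$ potentials for all $\beta<1$, but has unbounded coefficients on every open set. We also prove that the critical H\"older exponents of the eigencurrents of hyperbolic automorphisms of projective $K3$ surfaces fill exactly the interval $(0,2)$.
\end{abstract}

\maketitle

\section{Introduction}
A nef $(1,1)$ class $[\alpha]$ on a compact K\"ahler manifold is a limit of K\"ahler classes, so by weak compactness it contains a closed positive current. One may ask for such a current which:
\begin{itemize}
\item[(1)] is smooth, in which case $[\alpha]$ is called {\em semipositive};
\item[(2)] has bounded coefficients, as happens if its local potentials are $C^{1,1}$;
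\item[(3)] has $C^{1,\beta}$ local potentials for every $\beta<1$;
\item[(4)] has H\"older continuous local potentials.
\end{itemize}
Each condition implies the next. To interpolate between them, write $C^\gamma$ for $C^{0,\gamma}$ if $0<\gamma\leq 1$ and for $C^{1,\gamma-1}$ if $1<\gamma<2$. We define the {\em critical exponent} $\reg[\alpha]\in[0,2]$ as the supremum of those $\gamma\in(0,2)$ for which $[\alpha]$ contains a closed positive current with $C^\gamma$ local potentials (and as $0$ if there are none). A semipositive class has critical exponent $2$.

On a $K3$ surface, nef classes which are big or rational are semipositive \cite[Theorem 1.3, Proposition 1.4]{FT1}. The main theorem of Filip--Tosatti \cite[Theorem 1.5]{FT1} says that this fails for (a) some nef class on a non-projective $K3$ surface, and (b) some nef $\R$-divisor on a projective one. Their examples are the eigenclasses $[\eta_\pm]$ of hyperbolic (i.e. positive entropy) automorphisms. By Cantat \cite{Ca} these classes are {\em rigid}, meaning that each contains a unique closed positive current $\eta_\pm$. The Kummer rigidity theorem of Cantat--Dupont \cite{CD}, extended to non-projective surfaces in \cite{FT2}, prevents these currents from being smooth when the automorphism does not come from a torus.

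In the positive direction, Dinh--Sibony \cite{DS} proved that $\reg[\eta_\pm]>0$, see also Diller--Guedj \cite{DG}. Many more rigid classes are now known \cite{FT3,SSV,FO}, some of them with continuous potentials; see \cite{To} for a survey. These results do not say where between $C^0$ and $C^2$ the regularity is lost. To our knowledge, it was not known whether a nef class on a $K3$ surface which is not semipositive can have $C^1$ potentials.

Our main result is that the loss can occur anywhere, even at the very end of the scale:

\begin{theorem}\label{main}
The following hold.
\begin{itemize}
\item[(a)] For every $\gamma\in(0,2]$ there is a non-projective $K3$ surface with a rigid nef $(1,1)$ class $[\alpha]$ which is not semipositive and has $\reg[\alpha]=\gamma$. For $\gamma=2$, the closed positive current in $[\alpha]$ has $C^{1,\beta}$ potentials for every $\beta<1$, and its coefficients are not bounded on any nonempty open set.
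\item[(b)] For every $\gamma\in(0,2)$ there is a projective $K3$ surface with a nef $\R$-divisor $D$ such that $c_1(D)$ is rigid and $\reg c_1(D)=\gamma$. In particular, $D$ is not Hermitian semipositive.
\end{itemize}
\end{theorem}

Thus $(3)\not\Rightarrow(2)$ on $K3$ surfaces. The divisors in part (b) are eigenclasses, and for eigenclasses the range of exponents is optimal:

\begin{theorem}\label{spectrum}
As $T$ ranges over all hyperbolic automorphisms of projective $K3$ surfaces, the set of values of $\reg[\eta_+]$ is exactly the open interval $(0,2)$.
\end{theorem}

We will see that Kummer examples have exponent at most $1$. So although they are the only automorphisms whose measure of maximal entropy is absolutely continuous, they do not have the most regular potentials. We do not decide whether an irrational nef $\R$-divisor of volume zero which is not an eigenclass can have exponent $2$, nor whether $(2)\Rightarrow(1)$ on $K3$ surfaces.

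The main difficulty is to make the exponent large. We approach a nef class along a geodesic of unit volume K\"ahler classes and consider their Ricci-flat metrics $\omega_t$, as is done for eigenclasses in \cite{FT2}. The derivative $\dot\omega_t$ is a harmonic form of $L^2$ norm $1$, and the limiting current is almost $C^{1,1}$ at the level of potentials if the $L^\infty$ norm of $\dot\omega_t$ is close to $1$ most of the time. In Section \ref{harm} we use the metrics of Gross--Wilson \cite{GW} to find a harmonic form with this property on collapsed elliptic $K3$ surfaces. In Section \ref{smooth} we construct a modular curve of Ricci-flat metrics, along all of whose geodesics the derivative in the cusps is this particular form. The complex structure depends on the geodesic, and is related to the elliptic one by a hyperk\"ahler rotation. Geodesics with longer and longer cusp excursions give the exponent $2$. Closed geodesics give automorphisms with exponent close to $2$, and in Section \ref{rough} we deform these to obtain all smaller values.

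\section{Harmonic forms on collapsing $K3$ surfaces}\label{harm}
In this section we prove the estimate on which the construction rests. Let $\omega$ be a Ricci-flat K\"ahler form on a $K3$ surface with $\int\omega^2=1$. The probability measure $\dVol=\omega^2$ depends only on the complex structure. We scale the pointwise norm on $2$-forms so that $|\omega|=1$. A real anti-self-dual form $\alpha$ is a $(1,1)$ form with $\alpha\wedge\omega=0$, and it satisfies
\begin{equation}\label{eig}
-|\alpha|\,\omega\leq\alpha\leq|\alpha|\,\omega,\qquad \alpha^2=-|\alpha|^2\omega^2 .
\end{equation}
If moreover $\int\alpha^2=-1$, we define a function $\psi$ by
\begin{equation}\label{psi}
\ddbar\psi\wedge\omega=(|\alpha|^2-1)\,\omega^2,\qquad \int\psi\dVol=0 .
\end{equation}
This is a Poisson equation, so $\psi$ depends only on $\alpha$ and on the Riemannian metric.

\begin{proposition}\label{key}
Fix an elliptic $K3$ surface $J\to\mathbb{P}^1$ with a section and $24$ nodal fibers. Let $\pi:Y\to\mathbb{P}^1$ be an elliptic $K3$ surface with Jacobian $J$ and fiber class $e$. Let $\omega$ be a Ricci-flat K\"ahler form on $Y$ with $\int_Y\omega^2=1$ and $e\cdot[\omega]=\ve$, and let $\alpha$ be the harmonic form in the class $\ve^{-1}e-[\omega]$, which is anti-self-dual with $\int_Y\alpha^2=-1$. Then as $\ve\to0$, uniformly in $Y$ and $\omega$:
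\begin{itemize}
\item[(i)] $\max_Y|\alpha|\leq 1+O(1/|\log\ve|)$;
\item[(ii)] $\max_Y|\psi|=O(\ve^{-\delta})$ for every $\delta>0$;
\item[(iii)] $|\omega+\alpha-\ve^{-1}\pi^*\pi_*\dVol|=O(\ve^N)$ for every $N$, over any fixed compact set of regular values of $\pi$.
\end{itemize}
\end{proposition}

Before giving the proof we recall what $\omega$ looks like.

\medskip
\noindent\textbf{The Gross--Wilson metrics.}
Put $\omega_B=(2\ve)^{-1}\pi_*\dVol$. Gross and Wilson \cite[\S\S2--4, in particular Theorem 4.5 and its proof]{GW} construct a K\"ahler form $\omega'\in[\omega]$ of diameter $O(\ve^{-1/2})$ which agrees with the following two models, up to errors $O(e^{-c/\ve})$ in every $C^k$ norm. Their construction is uniform over all $Y$ with Jacobian $J$ and all K\"ahler classes as above. It involves coordinate discs $U_j=\{|z|<\rho\}$, depending only on $J$, centered at the critical values of $\pi$.

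Outside slightly smaller discs, the model is a {\em semi-flat} metric $\omega_{sf}$, locally over the base isometric to the standard one on $J$ \cite[Example 2.2]{GW}. Its volume form is $\dVol$, and $\pi$ is a Riemannian submersion onto $\omega_B$. Hence $2\pi^*\omega_B-\omega_{sf}$ is anti-self-dual of norm $1$.

Over $U_j$ the model is the {\em Ooguri--Vafa} metric, which also has volume form $\dVol$. The complement of the node in $\pi^{-1}(U_j)$ is a circle bundle over $((\R/\ve\Z)\times U_j)\setminus\{0\}$. In coordinates $x$ and $z=y_1+iy_2$, the metric and its K\"ahler form are
\[
V(dx^2+|dz|^2)+V^{-1}\vartheta^2,\qquad \omega_{OV}=dx\wedge\vartheta+V\,dy_1\wedge dy_2 .
\]
Here $\vartheta$ is a connection form of period $1$ with $d\vartheta=*dV$, and
\[
V=\frac1\ve\Big(G\Big(\frac x\ve,\frac z\ve\Big)+\frac1{2\pi}\log\frac1\ve+h(z)\Big),
\]
where $h$ is a fixed harmonic function and $G$ is the Green function of $(\R/\Z)\times\C$. In these coordinates $*,\nabla,\Delta$ and the distance $r$ to the origin are Euclidean. The function $G-1/(4\pi r)$ is smooth near $0$, while $G+\frac1{2\pi}\log|z|$ has average zero in $x$ and decays exponentially, with all its derivatives, as $|z|\to\infty$. The average of $V$ in $x$ is
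\begin{equation}\label{V0}
V_0=\frac1\ve\Big(h(z)-\frac{1}{2\pi}\log|z|\Big)\geq\frac c\ve,\qquad\text{and}\qquad \omega_B=V_0\,dy_1\wedge dy_2 .
\end{equation}

Call a family of tensors {\em negligible} if its $C^k$ norm with respect to $\omega'$ is $O(\ve^N)$ for all $k$ and $N$. We claim that $\omega-\omega'$ is negligible on all of $Y$ (compare \cite[\S5]{GW}). The formulas for the models show that for each $k$ there is $N$ such that every point is the center of a coordinate ball of radius $\ve^N$ in which the metric is uniformly equivalent to the Euclidean one and has $C^k$ norm at most $\ve^{-N}$. Near a node one uses the Hopf coordinates of \cite[Example 2.5]{GW}. So the constants in the Schauder estimates are polynomial in $1/\ve$. The same holds for the Poincar\'e constant, because the diameter is $O(\ve^{-1/2})$ and the Ricci curvature is negligible. Thus the inverse of the Laplacian on functions of average zero has polynomial norm as a map $C^{k,1/2}\to C^{k+2,1/2}$. Since $\dVol-\omega'^2$ is negligible, the contraction principle solves $(\omega'+\ddbar u)^2=\dVol$ with $u$ negligible. By uniqueness, $\omega=\omega'+\ddbar u$.

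\begin{proof}[Proof of Proposition \ref{key}]
{\em Step 1: a harmonic form for the Ooguri--Vafa metric.} We use a well-known ansatz, see e.g. \cite{Ru}. For a function $f(x,z)$, the form $V*df-df\wedge\vartheta$ is anti-self-dual of norm $|\nabla f|$, and its differential is $\Delta(Vf)\,dx\wedge dy_1\wedge dy_2$. Define
\[
k(x,z)=\frac1{4\pi}\Bigg(\lim_{N\to\infty}\sum_{|n|\leq N}\frac{x-n}{\sqrt{(x-n)^2+|z|^2}}-2x\Bigg).
\]
This function is odd and $1$-periodic in $x$. Since $\Delta(x/r)=2\partial_x(1/r)$, we have $\Delta k=2\partial_xG$. Moreover
\[
4\pi\,\partial_xk=\sum_{n\in\Z}\frac{|z|^2}{((x-n)^2+|z|^2)^{3/2}}-2,
\]
so by Poisson summation $k$ and its derivatives decay exponentially as $|z|\to\infty$. Set
\[
K(x,z)=k\Big(\frac x\ve,\frac z\ve\Big),\qquad f=x-\frac KV,\qquad \alpha_{OV}=V*df-df\wedge\vartheta .
\]
Then $df$ is single-valued and $\Delta(Vf)=2\partial_xV-\Delta K=0$, so $\alpha_{OV}$ is closed.

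To estimate its norm, divide the coordinates $x,z$ by $\ve$ until the end of this step, and put $\widetilde V=\ve V$ and $m=2\log(1/\ve)$. Then $|\alpha_{OV}|=|\nabla(x-k/\widetilde V)|$. We consider three regions.

Where $|z|\geq\ve^{-\delta}$, for any fixed $0<\delta\leq\frac12$, we have $\widetilde V\geq c$ and $\nabla\widetilde V$ is bounded. By the decay of $k$, we get $|\alpha_{OV}|=1+O(\ve^N)$ for all $N$.

Where $|z|\leq\ve^{-1/2}$ and $r\geq\frac14$, we have $\widetilde V\geq cm$, while $k,\nabla k$ and $\nabla\widetilde V$ are bounded. Hence $|\alpha_{OV}|=1+O(1/m)$.

Where $r\leq\frac14$, write $4\pi\widetilde V=1/r+m+q$ and $4\pi k=x/r+p$. Here $p$ and $q$ are uniformly bounded in $C^1$, and $p(0)=0$. Then
\[
x-\frac k{\widetilde V}=\frac{mrx}{1+mr}-\frac{rp}{1+mr+rq}+\frac{xrq}{(1+mr)(1+mr+rq)} .
\]
The last two numerators are $O(r^2)$ with gradient $O(r)$, so the last two terms have gradient $O(r/(1+mr))=O(1/m)$. Writing $x=r\cos\phi$, the first term is $F(r)\cos\phi$ with $F=mr^2/(1+mr)$. Both $F'=1-(1+mr)^{-2}$ and $F/r$ lie in $[0,1]$, so
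\[
|\nabla(F\cos\phi)|^2=(F')^2\cos^2\phi+(F/r)^2\sin^2\phi\leq1 .
\]
Altogether $|\alpha_{OV}|\leq1+O(1/m)$. Being bounded, closed and coclosed, $\alpha_{OV}$ extends smoothly across the node.

{\em Step 2: gluing.} From $d\vartheta=*dV$ and \eqref{V0} we obtain
\[
\omega_{OV}+\alpha_{OV}-2\pi^*\omega_B=\Xi+d\Big(\frac KV\vartheta\Big),\qquad \Xi=2(V-V_0)\,dy_1\wedge dy_2-*dK .
\]
Over any fixed annulus in $U_j\setminus\{0\}$, the form $\Xi$ is closed, negligible, and has average zero in $x$. By Cartan's formula $\Xi=d(\partial_x^{-1}\iota_{\partial_x}\Xi)$, where $\partial_x^{-1}$ denotes the primitive with average zero. So the left hand side has a negligible primitive there. Cutting off this primitive, we get a closed form $\Theta$ on $Y$ which equals $2\pi^*\omega_B$ outside compact subsets of the $\pi^{-1}(U_j)$, and differs negligibly from $\omega_{OV}+\alpha_{OV}$ over each $U_j$. In particular the self-dual part of $\Theta-\omega$ is negligible.

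Up to the pullback of a smooth form on $\mathbb{P}^1$, the form $\Theta$ has compact support in $\bigcup_j\pi^{-1}(U_j)$. The fibers are irreducible, so $[\Theta]=c_\ve\ve^{-1}e$ for some $c_\ve\in\R$. Here $c_\ve-1=\int_Y(\Theta-\omega)\wedge\omega$ is negligible. Therefore
\[
\beta=c_\ve^{-1}\Theta-\omega-\alpha
\]
is exact, and its self-dual part $\beta^+$ is negligible. Exactness gives $\norm{\beta^-}_{L^2}=\norm{\beta^+}_{L^2}$ and $(d+d^*)\beta=2d^*\beta^+$. By the elliptic estimates with polynomial constants, $\beta$ is negligible. Hence so is $\alpha-(\Theta-\omega)$, which proves (i) and (iii).

{\em Step 3: the function $\psi$.} By Steps 1 and 2, the function $|\alpha|^2-1$ is bounded, and it is $O(\ve^N)$ except over the discs $\{|z|\leq\ve^{1-\delta}\}$. By \eqref{V0} their preimage has volume $O(\ve^{2-3\delta})$. On a compact Ricci-flat $4$-manifold with its normalized measure, functions of average zero satisfy $\norm{u}_{L^4}\leq C\diam\cdot\norm{\nabla u}_{L^2}$ with $C$ universal \cite{Ga}. Moser iteration then gives, for every $s>2$,
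\[
\max_Y|\psi|\leq C_s\diam(Y)^2\,\big\||\alpha|^2-1\big\|_{L^s}=O\big(\ve^{-1+(2-3\delta)/s}\big).
\]
Taking $\delta$ small and $s$ close to $2$ proves (ii).
\end{proof}

\section{Almost smooth positive currents}\label{smooth}
In this section we prove the case $\gamma=2$ of Theorem \ref{main} (a). We use freely the Torelli theorems, the surjectivity of the period map and the description of the K\"ahler cone of a $K3$ surface \cite{BHPV,Hu}. A {\em root} is an integral class of square $-2$.

\medskip
\noindent\textbf{A modular curve of Ricci-flat metrics.}
Let $\mathrm{SL}_2(\Z)$ act on the real torus $A=(\R^2\otimes\R^2)/(\Z^2\otimes\Z^2)$ through the first factor. Then $H^2(A,\R)$ is the orthogonal sum of $\mathrm{Sym}^2\R^2$ and a trivial representation. We orient $A$ so that the first summand has signature $(2,1)$.

Let $\Lambda$ be the second cohomology lattice of the Kummer surface of $A$; it is the same for all complex structures on the torus with this orientation. It contains $H^2(A,\Z)$, with its form multiplied by $2$, as the orthogonal complement of the sixteen exceptional curves \cite[VIII.5]{BHPV}. Let $W\subset\Lambda$ be the primitive sublattice spanning $\mathrm{Sym}^2\R^2$. All squares in $W$ are divisible by $4$, so $W$ has no roots.

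Fix a torsion-free subgroup $\Gamma\subset\mathrm{SL}_2(\Z)$ of finite index which acts trivially on $W^*/W$ and on the $2$-torsion points of $A$. Its action on $W$ extends to $\Lambda$ by the identity on $W^\perp$, and we view $\Gamma$ as a group of isometries of $\Lambda$. Let $\HH$ be one sheet of $\{a\in W_\R: a^2=-1\}$. It is a hyperbolic plane, and $\Gamma\backslash\HH$ is a finite cover of the modular curve. We identify $\partial\HH$ with $\mathbb{P}^1(\R)$, so that rational points correspond to rational isotropic rays.

\begin{lemma}\label{generic}
There is $b\in W_\R^\perp$ with $b^2=1$ and $b^\perp\cap\Lambda=W$ which has the following property. If $e\in W$ is primitive and isotropic, and $n\in W_\R\cap e^\perp$ has $n^2=1$, then on a marked $K3$ surface with period $n+ib$ one of $\pm e$ is the fiber class of an elliptic fibration with $24$ nodal fibers. Only finitely many Jacobians occur among these fibrations.
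\end{lemma}
\begin{proof}
The space $W_\R^\perp$ has signature $(1,18)$, and almost every $b$ in its unit hyperboloid satisfies $b^\perp\cap\Lambda=W$. The N\'eron--Severi group is then contained in $W$, so it has no roots. Hence one of $\pm e$ is nef and defines an elliptic fibration. Its Jacobian has the same singular fibers, and is determined by the period $n+ib$ taken in $(e^\perp/e)\otimes\C$, see \cite[\S1]{GW}. Modulo $e$ the vector $n$ is unique up to sign, and $\Gamma$ has finitely many orbits on the vectors $e$. This gives the finiteness.

Weierstrass fibrations whose discriminant has a multiple zero depend on $17$ moduli. So their periods lie in a countable union of complex submanifolds of positive codimension in the $18$-dimensional period domain of $e^\perp/e$. The map $b\mapsto[n+ib]$ is a real analytic, totally real embedding of the $18$-dimensional hyperboloid into this domain. Thus almost every $b$ avoids these submanifolds, for all of the countably many $e$.
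\end{proof}

We fix such a $b$, and an orientation of $W_\R$. Complete $a\in\HH$ to a positive orthogonal basis $(a,\kappa,n)$ of $W_\R$ with $\kappa^2=n^2=1$. Since no root is orthogonal to $b$, there is a unique marked $K3$ surface with period $n+ib$ on which $\kappa$ is K\"ahler, and its K\"ahler cone is the whole positive cone. Give it the Ricci-flat metric in the class $\kappa$. Rotating $(\kappa,n)$ amounts to a hyperk\"ahler rotation, so the resulting marked Riemannian manifold $M_a$ depends only on $a$.

The harmonic form $\alpha_a$ on $M_a$ in the class $a$ is anti-self-dual, because $a$ is orthogonal to $\kappa,n,b$. Let $\psi_a$ be the associated function \eqref{psi}, and put
\[
\nu(a)=\max_{M_a}|\alpha_a|\geq1,\qquad \Psi(a)=\max_{M_a}|\psi_a| .
\]
These are continuous $\Gamma$-invariant functions on $\HH$.

Let $e\in W$ be the primitive isotropic vector defining a rational point of $\partial\HH$. We can choose $\kappa$ so that $e=\ve(a+\kappa)$, where $\ve=-e\cdot a=e\cdot\kappa$. Then $a=\ve^{-1}e-\kappa$, and by Lemma \ref{generic} we are in the setting of Proposition \ref{key}. The sets $\{\ve<\mathrm{const}\}$ are the horoballs at $e$. Given a base point $o\in\HH$, we have $\ve\geq c\exp(-\dist(o,a))$ with $c>0$ independent of $e$. We conclude that
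\begin{equation}\label{cusp}
\nu(a)\to1\ \text{ in the cusps of }\Gamma\backslash\HH,\qquad \Psi(a)\leq C_\delta\, e^{\delta\dist(o,a)}\ \text{ for all }\delta>0 .
\end{equation}
In particular $\nu$ is bounded.

\medskip
\noindent\textbf{The current of a geodesic ray.}
Given $\xi\in\partial\HH$, choose the basis $(o,\kappa,n)$ so that the geodesic ray from $o$ to $\xi$ and its velocity are
\[
a_t=o\cosh t+\kappa\sinh t,\qquad \kappa_t=o\sinh t+\kappa\cosh t .
\]
Let $X_\xi$ be the corresponding $K3$ surface with period $n+ib$. As $\xi$ varies, these surfaces form a smooth family of complex structures on the fixed manifold $M_o$. All the classes $\kappa_t$ are K\"ahler on $X_\xi$, and
\[
\eta_\xi=o+\kappa=e^{-t}(a_t+\kappa_t)=\lim_{t\to\infty}2e^{-t}\kappa_t
\]
is nef. Let $\omega_t$ be the Ricci-flat K\"ahler form in $\kappa_t$. It depends smoothly on $(\xi,t)$, and $(X_\xi,\omega_t)$ is isometric to $M_{a_t}$.

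Differentiating $\omega_t^2=\dVol$ gives $\dot\omega_t\wedge\omega_t=0$. So $\dot\omega_t$ is closed and anti-self-dual, and its class is $\dot\kappa_t=a_t$. In other words $\dot\omega_t=\alpha_{a_t}$, and \eqref{eig} yields
\begin{equation}\label{lip}
\omega_t\leq\exp\Big(\int_0^t\nu(a_s)\,ds\Big)\,\omega_0\qquad(t\geq0).
\end{equation}
We set
\[
\bar\nu(\xi)=\limsup_{t\to\infty}\frac1t\int_0^t\nu(a_s)\,ds .
\]
To pass from \eqref{lip} to H\"older estimates we use a standard interpolation.

\begin{lemma}\label{interp}
Let $p,q>0$, and let $u_j$ be smooth functions on a compact K\"ahler manifold such that for every $\delta>0$
\[
|u_j|\leq C_\delta e^{(\delta-p)j},\qquad |\ddbar u_j|\leq C_\delta e^{(\delta+2q-p)j}.
\]
Then $\sum_{j\geq0}u_j\in C^\gamma$ for all $0<\gamma<\min(2,p/q)$.
\end{lemma}
\begin{proof}
Rescaling the interior $W^{2,s}$ estimates for the Laplacian, with $s$ large, gives
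\[
\norm{u}_{C^\gamma}\leq C\big(r^{-\gamma}\norm{u}_{L^\infty}+r^{2-\gamma}\norm{\Delta u}_{L^\infty}\big)
\]
for $0<\gamma<2$ and $0<r\leq1$. With $r=e^{-qj}$ we get $\norm{u_j}_{C^\gamma}\leq C_\delta e^{(\delta+\gamma q-p)j}$, which is summable for small $\delta$.
\end{proof}

\begin{proposition}\label{currents}
For every $\xi\in\partial\HH$ there is a closed positive current $S_\xi$ on $X_\xi$ in the class $\eta_\xi$, such that:
\begin{itemize}
\item[(i)] $S_\xi$ has $C^\gamma$ potentials for all $\gamma<2/\bar\nu(\xi)$.
\item[(ii)] As a current on $M_o$, $S_\xi$ depends continuously on $\xi$.
\item[(iii)] If $\xi$ is irrational, then $\eta_\xi$ is rigid.
\item[(iv)] If $\xi$ is rational and $\pi:X_\xi\to\mathbb{P}^1$ is the elliptic fibration defined by $\eta_\xi$, then away from the singular fibers $S_\xi$ is a positive multiple of $\pi^*\pi_*\dVol$.
\end{itemize}
\end{proposition}
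\begin{proof}
The closed $(1,1)$ forms $\theta_t=e^{-t}(\omega_t+\alpha_{a_t})$ all lie in the class $\eta_\xi$, so $\dot\theta_t$ is $\ddbar$-exact. Differentiating $\theta_t\wedge\omega_t=e^{-t}\dVol$ and using \eqref{eig}, we find
\[
\dot\theta_t\wedge\omega_t=-e^{-t}\dVol-\theta_t\wedge\alpha_{a_t}=e^{-t}(|\alpha_{a_t}|^2-1)\dVol .
\]
Hence $\dot\theta_t=e^{-t}\ddbar\psi_{a_t}$. We define
\[
S_\xi=\lim_{t\to\infty}\theta_t=\theta_0+\ddbar\int_0^\infty e^{-t}\psi_{a_t}\,dt .
\]
By \eqref{cusp} the integral converges uniformly on $\partial\HH\times M_o$, which proves (ii). Since $\frac{d}{dt}(e^t\omega_t)=e^{2t}\theta_t$, we also have
\[
2e^{-t}\omega_t=2e^{-2t}\omega_0+\int_0^t2e^{2(s-t)}\theta_s\,ds\longrightarrow S_\xi ,
\]
so $S_\xi$ is positive.

For (i), put $u_j=\int_j^{j+1}e^{-t}\psi_{a_t}\,dt$, so that $\ddbar u_j=\theta_{j+1}-\theta_j$. As $\nu$ is bounded, we have $\pm\theta_t\leq Ce^{-t}\omega_t$. By \eqref{cusp} and \eqref{lip}, Lemma \ref{interp} applies on $(X_\xi,\omega_0)$ with $p=1$ and $q=\bar\nu(\xi)/2$.

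Part (iii) follows from the usual $L^1$ argument, compare \cite{FT1,SSV,FO}. Suppose that $S=S_\xi+\ddbar v$ is positive, with $\int v\dVol=0$. Both $e^tS$ and $e^tS_\xi$ have mass $e^t\eta_\xi\cdot\kappa_t=1$ with respect to $\omega_t$. So the $\omega_t$-Laplacian of $e^tv$ is a measure of bounded total variation. Since $\xi$ is irrational, $a_t$ returns to a compact subset of $\Gamma\backslash\HH$ along a sequence $t\to\infty$. Along this sequence the Green operators are uniformly bounded from measures to $L^1$. Thus $e^t\norm{v}_{L^1(\dVol)}\leq C$, and $v=0$.

In case (iv), the fibers of $\pi$ have $\omega_t$-area $\ve=\ve_0e^{-t}$. By Proposition \ref{key} (iii) and \eqref{lip}, the forms $\theta_t$ converge to $\ve_0^{-1}\pi^*\pi_*\dVol$, locally uniformly away from the singular fibers.
\end{proof}

\begin{theorem}\label{two}
There is $\xi\in\partial\HH$ such that $X_\xi$ is not projective, $\eta_\xi$ is rigid, $S_\xi$ has $C^{1,\beta}$ potentials for all $\beta<1$, and the coefficients of $S_\xi$ are not bounded on any nonempty open set.
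\end{theorem}
\begin{proof}
Let $\mathcal{K}\subset[0,1]\subset\partial\HH$ be the closure of the set of infinite continued fractions $[0;c_1,c_2,\dots]$ with $c_j\geq j$ for all $j$. These are exactly the irrational points of $\mathcal{K}$. Their finite truncations also lie in $\mathcal{K}$. So both the rational and the irrational points are dense in $\mathcal{K}$, and $\mathcal{K}$ has no isolated points.

Recall that the geodesic ray towards $[0;c_1,c_2,\dots]$ makes successive excursions into the cusp of the modular curve, of lengths $2\log c_j+O(1)$ \cite{Se}. During each of them it spends a bounded time in any given compact set. Hence \eqref{cusp} gives $\bar\nu(\xi)=1$ for every irrational $\xi\in\mathcal{K}$. By Proposition \ref{currents}, for all these $\xi$ the class $\eta_\xi$ is rigid and $S_\xi$ has $C^{1,\beta}$ potentials for all $\beta<1$.

If $X_\xi$ is projective, then $n$ is orthogonal to some $w\in W$ with $w^2>0$. For a given $w$ this leaves two choices of $\xi$. So $X_\xi$ is projective for only countably many $\xi$.

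For a nonempty open set $U\subset M_o$ and an integer $N$, let
\[
\mathcal{F}_{U,N}=\{\xi\in\mathcal{K}:\ S_\xi\wedge\omega_0\leq N\dVol\text{ on }U\},
\]
where $\omega_0$ is the K\"ahler form of $M_o$ for the complex structure $X_\xi$. This set is closed by Proposition \ref{currents} (ii). We claim that it has empty interior in $\mathcal{K}$.

Let $\mathcal{U}\subset\mathcal{K}$ be open and nonempty. At the rational points of $\mathcal{U}$ the current has full support, by Proposition \ref{currents} (iv). By continuity there is an irrational $\xi\in\mathcal{U}$ with $S_\xi|_U\neq0$. Take rational points $\xi_j\in\mathcal{U}$ converging to $\xi$, and a singular fiber $F_j\subset X_{\xi_j}$. Rescale the currents of integration on $F_j$ so that they lie in the classes $\eta_{\xi_j}$. Every weak limit of these is a closed positive current on $X_\xi$ in the class $\eta_\xi$, so it equals $S_\xi$. Hence $F_j$ meets $U$ for large $j$. But by Proposition \ref{currents} (iv) and \eqref{V0}, the trace of $S_{\xi_j}$ blows up logarithmically at every smooth point of $F_j$. So $\xi_j\notin\mathcal{F}_{U,N}$, which proves the claim.

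Let $U$ run over a countable basis of $M_o$. By Baire's theorem there is an irrational $\xi\in\mathcal{K}$ which lies in no $\mathcal{F}_{U,N}$ and for which $X_\xi$ is not projective.
\end{proof}

\begin{remark}
For this $\xi$, any sequence of K\"ahler metrics on $X_\xi$ whose classes tend to $\eta_\xi$ converges weakly to $S_\xi$. So no such sequence, Ricci-flat or not, is uniformly bounded on any nonempty open set.
\end{remark}

\section{Positive currents of prescribed roughness}\label{rough}
In this section we prove Theorem \ref{spectrum} and complete the proof of Theorem \ref{main}. We begin with some facts from dynamics.

\medskip
\noindent\textbf{The maximal Lyapunov exponent.}
Let $T$ be a hyperbolic automorphism of a $K3$ surface $X$, with holomorphic $2$-form $\Omega$, and let $\lambda>1$ be the spectral radius of $T^*$. The eigencurrents have H\"older continuous potentials and satisfy $T^*\eta_\pm=\lambda^{\pm1}\eta_\pm$ \cite{Ca,DS}. Put
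\[
\chi(T)=\lim_{j\to\infty}\frac1j\log\max_X\norm{DT^j}=\inf_{j\geq1}\frac1j\log\max_X\norm{DT^j}.
\]
For a K\"ahler form $\omega$, the integral $\int_X(T^j)^*\omega\wedge\omega$ grows like $\lambda^j$, so $\chi(T)\geq\frac12\log\lambda$. For a saddle point $p$ of period $m$ with unstable multiplier $\sigma$, put $\chi(p)=\frac1m\log|\sigma|$. Then
\begin{equation}\label{saddle}
\chi(T)=\sup\{\chi(p):\ p\text{ a saddle periodic point}\}.
\end{equation}
Indeed, $\chi(T)$ is the supremum of the top Lyapunov exponents of ergodic invariant measures \cite{Sc}. Since $T$ is holomorphic and preserves volume, an ergodic measure with positive top exponent is hyperbolic. The exponents of such a measure are approximated by those of saddle orbits, by a theorem of Wang--Sun \cite{WS} based on Katok's closing lemma \cite{Ka}.

\medskip
\noindent\textbf{The critical exponent of an eigenclass.}
We will use the following elementary fact. If a closed positive current $S$ has $C^\gamma$ potentials with $\gamma<2$, then its restriction to a fixed holomorphic disc satisfies
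\begin{equation}\label{mass}
\int_{D_r}S\leq Cr^\gamma
\end{equation}
on small subdiscs $D_r$ of radius $r$. To see this, subtract an affine function from the potential and integrate by parts against a cutoff function.

For $\tau=0$ and exponents below $1$, the lower bound in the next proposition is that of Dinh--Sibony, see \cite{DS,DG}. Deformations with periods of this form were studied by Verbitsky \cite{Ve}.

\begin{proposition}\label{formula}
Suppose that $T^*\Omega=\Omega$ and that $[\eta_+]+[\eta_-]$ is a K\"ahler class. For small $\tau\in\C$, let $X_\tau$ be the deformation of $X=X_0$ with period $[\Omega]+\tau[\eta_+]$. Then $[\eta_+]$ is a rigid nef $(1,1)$ class on $X_\tau$, and its critical exponent on $X_\tau$ is $\log\lambda/\chi(T)$.
\end{proposition}
\begin{proof}
Let $\mathcal{X}$ be the total space of the family $X_\tau$ over a small disc. By universality of the Kuranishi family and the local Torelli theorem, $T$ extends to a holomorphic map $T:\mathcal{X}\to\mathcal{X}$ which restricts to isomorphisms $X_\tau\to X_{\tau/\lambda}$. These preserve the probability measures $\dVol$ of the fibers. All orbits approach $X_0$, so by continuity and submultiplicativity
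\[
\norm{D(T^j|_{X_\tau})}\leq C_\delta e^{(\chi(T)+\delta)j}\qquad\text{for all }\delta>0.
\]

Choose a smooth family of closed real $(1,1)$ forms $\theta_\tau$ on $X_\tau$ in the class $[\eta_+]$. There is a smooth function $u$ on $\mathcal{X}$ with $\lambda^{-1}T^*\theta_{\tau/\lambda}=\theta_\tau+\ddbar u$ on each fiber. Then
\[
S_\tau:=\lim_{j\to\infty}\lambda^{-j}(T^j)^*\theta_{\tau/\lambda^j}=\theta_\tau+\ddbar\sum_{j\geq0}\lambda^{-j}u\circ T^j .
\]
The series is continuous on $\mathcal{X}$, and $T^*S_{\tau/\lambda}=\lambda S_\tau$. By Lemma \ref{interp} with $p=\log\lambda$ and $q=\chi(T)$, the potentials of $S_\tau$ are $C^\gamma$ for all $\gamma<\log\lambda/\chi(T)$.

Apply $\lambda^{-j}(T^j)^*$ to K\"ahler classes on $X_{\tau/\lambda^j}$ which converge to a K\"ahler class on $X$. The limit is a positive multiple of $[\eta_+]$, so this class is nef on $X_\tau$. Let $S$ be any closed positive current in it. Then $\lambda^jT^j_*S$ is a closed positive current in $[\eta_+]$ on $X_{\tau/\lambda^j}$, so it equals $\theta_{\tau/\lambda^j}+\ddbar v_j$ with $\norm{v_j}_{L^1}\leq C$. Since $\norm{\lambda^{-j}v_j\circ T^j}_{L^1}\to0$, pulling back and passing to the limit gives $S=S_\tau$. Thus $S_\tau$ is positive and the class is rigid.

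It remains to bound the exponent from above. Let $p\in X$ be a saddle point of period $m$ and unstable multiplier $\sigma$. Parametrize its unstable manifold by $\zeta:\C\to X$, with $T^m(\zeta(w))=\zeta(\sigma w)$. The masses $\mathfrak{m}_\pm(r)$ of $\zeta^*\eta_\pm$ on $\{|w|<r\}$ are nondecreasing, and $\mathfrak{m}_\pm(|\sigma|r)=\lambda^{\pm m}\mathfrak{m}_\pm(r)$. So $\mathfrak{m}_-=0$, and $\mathfrak{m}_+$ is either zero or everywhere positive. We exclude the first case as in \cite{DS}. Write $\eta_++\eta_-=\omega+\ddbar\vp$ with $\omega$ K\"ahler and $\vp$ continuous. If $\mathfrak{m}_+=0$, then $-\vp\circ\zeta$ is a bounded nonconstant subharmonic function on $\C$, which is impossible.

As a fixed point of $T^m$ on $\mathcal{X}$, the point $p$ has eigenvalues $\sigma,\sigma^{-1},\lambda^{-m}$. Its local stable manifold is a surface transverse to $X_0$, so it meets all nearby fibers. Replacing $X_\tau$ by an isomorphic fiber $X_{\tau/\lambda^j}$, we can therefore find a holomorphic disc in $X_\tau$ which crosses this stable manifold transversally.

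Fix $\delta>0$. By the inclination lemma, applied in a small enough neighborhood of $p$, our disc contains subdiscs $D^{(j)}$ of diameter at most $Ce^{-(\chi(p)-\delta)mj}$ whose images $T^{mj}(D^{(j)})$ converge to a neighborhood of $p$ in the unstable manifold. The potentials are continuous on $\mathcal{X}$ and $\mathfrak{m}_+>0$, so for large $j$
\[
\int_{D^{(j)}}S_\tau=\lambda^{-mj}\int_{T^{mj}(D^{(j)})}S_{\tau/\lambda^{mj}}\geq c\lambda^{-mj}.
\]
If $S_\tau$ has $C^\gamma$ potentials, then \eqref{mass} gives $\gamma(\chi(p)-\delta)\leq\log\lambda$. We conclude by letting $\delta\to0$ and using \eqref{saddle}.
\end{proof}

\noindent\textbf{Automorphisms with a given exponent.}
The first step of the next proof produces automorphisms whose derivative is almost as small as their entropy allows. For rational maps of $\mathbb{P}^1$, the analogous phenomenon was found by Barrett--Eremenko \cite{BE}, by a different method.

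\begin{proposition}\label{all}
For every $\gamma\in(0,2)$ there is a projective $K3$ surface with a hyperbolic automorphism $T$ which satisfies the hypotheses of Proposition \ref{formula} and has $\log\lambda/\chi(T)=\gamma$.
\end{proposition}
\begin{proof}
{\em Step 1: a large exponent.} We return to the notation of Section \ref{smooth}. Let $\xi=[0;N,N,N,\dots]$. The cusp excursions of a ray towards $\xi$ have length $2\log N+O(1)$, so $\bar\nu(\xi)\to1$ as $N\to\infty$, by \eqref{cusp}. Fix $N$ with $2/\bar\nu(\xi)>\max(\gamma,1)$.

The quadratic irrational $\xi$ is the attracting fixed point of a hyperbolic element $g\in\Gamma$. Take the base point $o$ on its axis, and let $\ell=\log\lambda$ be its translation length. Then $g$ fixes $n$ and $b$, and $g\kappa_t=\kappa_{t+\ell}$. By the Torelli theorem $g=T^*$ for an automorphism $T$ of $X_\xi$, with spectral radius $\lambda$. By uniqueness of Ricci-flat metrics, $(T^j)^*\omega_0=\omega_{j\ell}$. So \eqref{lip} gives $\chi(T)\leq\bar\nu(\xi)\ell/2$, and therefore
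\begin{equation}\label{large}
\log\lambda/\chi(T)>\max(\gamma,1).
\end{equation}

{\em Step 2: deforming $T$.} The fixed line $\R n$ of $g$ in $W_\R$ is rational, so $L=W\cap n^\perp$ is a lattice of signature $(1,1)$. The isometry $g$ is the identity on $L^\perp\subset\Lambda$, which has signature $(2,18)$. Let $\cD$ be the component of the period domain of $L^\perp$ which contains $[n+ib]$.

Let $\cD^\circ\subset\cD$ be the complement of the hyperplanes $v^\perp$, where $v$ runs over the roots whose projection $v_L$ to $L_\R$ satisfies $v_L^2\leq0$. If such a hyperplane meets $\cD$, then $v-v_L$ is a nonzero vector of the dual lattice of $L^\perp$, with square in $[-2,0)$. So these hyperplanes are locally finite, and $\cD^\circ$ is open and connected. It contains $[n+ib]$.

For $P\in\cD^\circ$, no root is orthogonal to both $P$ and some $\kappa_t$. Hence there is a unique marked $K3$ surface $X_P$ with period $P$ on which all the $\kappa_t$ are K\"ahler. It is projective, since its N\'eron--Severi group contains $L$, and it has an automorphism $T_P$ with $T_P^*=g$. This automorphism preserves the holomorphic $2$-form, and the sum of its eigenclasses $\kappa\pm o$ is K\"ahler. Locally in $P$, the pairs $(X_P,T_P)$ form a holomorphic family.

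The function $P\mapsto\chi(T_P)$ is upper semicontinuous, being an infimum of continuous functions. It is lower semicontinuous by \eqref{saddle}, because saddle points persist. So it is continuous on the connected set $\cD^\circ$. In view of \eqref{large}, it suffices to show that it is unbounded.

{\em Step 3: $\chi(T_P)$ is not constant.} The matrix which defines $g$ acts on $\R^2\otimes\R^2$ with two eigenplanes, whose eigenvalues are $s^{\pm1}$ with $s^2=\lambda$. Choose complex coordinates $z_1,z_2$ on these planes which induce the orientation of $A$. Then $A$ becomes a complex torus on which the matrix acts holomorphically. The induced automorphism $T'$ of its Kummer surface $X'$ preserves each exceptional curve, so it acts on $\Lambda$ by $g$. The period of $X'$ is fixed by $g$. After conjugating both coordinates if necessary, it lies in $\cD$.

In the chart $(z_1^2,z_2/z_1)$ of $X'$, the map $T'$ is $\mathrm{diag}(\lambda,\lambda^{-1})$. So $T'$ has a saddle fixed point with $\chi(p)=\log\lambda$. The pair $(X',T')$ deforms with its period in $\cD$, and the saddle persists. A very general nearby period $P$ has N\'eron--Severi group $L$, which has no roots. So $P\in\cD^\circ$, and by the Torelli theorem the deformed pair is isomorphic to $(X_P,T_P)$. Therefore $\inf_{\cD^\circ}\log\lambda/\chi(T_P)\leq1$. By \eqref{large}, $\chi(T_P)$ is not constant.

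{\em Step 4: $\chi(T_P)$ is unbounded.} Suppose that it is bounded, and fix $m\geq1$. A periodic curve of $T_P$ would be orthogonal to both eigenclasses, so there are none, and $T_P^m$ has finitely many fixed points. Consider the traces of $DT_P^m$ at these points, repeated according to multiplicity. Their elementary symmetric functions are holomorphic on $\cD^\circ$. They are bounded, since the eigenvalues have modulus at most $e^{m\chi(T_P)}$, so they extend to $\cD$.

Let $\Gamma'$ be the group of isometries of $\Lambda$ which are trivial on $L$ and preserve $\cD$. It has finite index in $O(L^\perp)$. It commutes with $g$ and only changes the marking of $(X_P,T_P)$. So our bounded holomorphic functions descend to $\Gamma'\backslash\cD$. This is an irreducible quasi-projective variety by Baily--Borel \cite{BB}, so they are constant. Since $\det DT_P^m=1$ at the fixed points, the set of multipliers is independent of $P$, for every $m$. By \eqref{saddle}, $\chi(T_P)$ is then constant, contradicting Step 3.
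\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Every value in $(0,2)$ occurs, by Propositions \ref{all} and \ref{formula} with $\tau=0$. The exponent is always positive by \cite{DS}, so we only have to exclude the value $2$.

Suppose first that $T$ is not a Kummer example in the sense of \cite{CD}. By the main theorem of that paper, the measure of maximal entropy $\mu$ is not absolutely continuous. As shown in the proof of \cite[Theorem 3.3 (iii)]{FT1}, for $\mu$-almost every $x$ the restriction of $\eta_+$ to the unstable manifold of $x$ then has pointwise dimension $d<2$ at $x$. By \eqref{mass}, $\reg[\eta_+]\leq d$.

If $T$ is a Kummer example, then $X$ is the minimal resolution of an orbifold covered by a torus. On the torus, $\eta_+$ and $\eta_-$ become $i\,dz_1\wedge d\bar z_1$ and $i\,dz_2\wedge d\bar z_2$ in suitable linear coordinates. These are smooth in the orbifold sense, but not on $X$. Indeed, the orbifold has at least one singular point, since $X$ is not covered by a torus. The local group there preserves both forms as well as $dz_1\wedge dz_2$. So it is generated by $\mathrm{diag}(e^{2\pi i/m},e^{-2\pi i/m})$ for some $m\geq2$. In the chart $(w_1,w_2)=(z_1^m,z_2/z_1^{m-1})$ of $X$, a potential of $\eta_+$ is $|w_1|^{2/m}$. Hence $\reg[\eta_+]\leq2/m\leq1$.
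\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
For $\gamma=2$, take the class $\eta_\xi$ of Theorem \ref{two}. It is not semipositive, since the only closed positive current it contains has unbounded coefficients.

Let now $\gamma\in(0,2)$, and take $(X,T)$ from Proposition \ref{all}. By Proposition \ref{formula}, the class $[\eta_+]$ is nef and rigid, with critical exponent $\gamma$, on each of the surfaces $X_\tau$. As $\gamma<2$, it is not semipositive on any of them. On $X_0=X$ it lies in $L_\R$, so it is the class of an $\R$-divisor. This proves (b).

An integral class $v$ is of type $(1,1)$ on $X_\tau$ if and only if $v\cdot[\Omega]+\tau\,v\cdot[\eta_+]=0$. For $\tau$ outside a countable set, this forces $v\cdot[\Omega]=v\cdot[\eta_+]=0$, and then $v^2\leq0$ by the Hodge index theorem on $X$. For these $\tau$ the surface $X_\tau$ is not projective, which proves (a).
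\end{proof}

\end{document}
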